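\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\cp}{\mathfrak{c}}
\newcommand{\Cont}{\mathrm{Cont}}
\newcommand{\Tate}{\mathrm{Tate}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\wh}{\widehat}

\title{Contact non-squeezing at large scale for arbitrary\\
prequantized domains in Liouville manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

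\begin{document}
\maketitle

\begin{abstract}
Let $M$ be any Liouville manifold and $U\subset M$ any bounded open set of
Hofer--Zehnder capacity at least $1$. We prove that no compactly supported
contact isotopy of $M\times S^1$ squeezes $U\times S^1$ into itself. For round
balls in $\R^{2n}$ this is the theorem of Chiu and Fraser. If $M$ is stabilized,
or if $U$ is star-shaped, we exclude all compactly supported contactomorphisms,
which proves a conjecture of Fraser. The constant $1$ is optimal in every $M$ of
dimension at least $4$. The proof uses $\Z_p$-equivariant Floer homology but does
not require computing it for $U$. We also determine exactly how much room is
needed to squeeze a small prequantized ball into itself.
\end{abstract}

\section{Introduction}\label{sec:intro}

A symplectomorphism cannot map the closure of a bounded open set into that set,
because it preserves volume, and Gromov's theorem \cite{gromov} supplies finer
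obstructions. Contact manifolds carry no invariant volume, so even the first
question is subtle. Eliashberg--Kim--Polterovich \cite{ekp} found that its answer
depends on scale.

Throughout, a \emph{Liouville manifold} $(M,\lambda)$ is the completion of a
connected Liouville domain $W$ of dimension $2n\ge2$. For $c>0$ we write
$m\mapsto cm$ for the Liouville flow at time $\log c$, which multiplies $\lambda$
by $c$. The \emph{core} of $M$ is $\bigcap_c cW$. Let $S^1=\R/\Z$ and give
$V=M\times S^1$ the contact form $\alpha=dt+\lambda$. For $D\subset M$ put
$\wh D=D\times S^1$. Let $\Cont(V)$ be the group of compactly supported
contactomorphisms and $\Cont_0(V)$ its identity component. Following
\cite{ekp,fraser}, we call $\psi\in\Cont(V)$ a \emph{coarse squeezing} of $\calU_1$
into $\calU_2$ if $\psi(\overline{\calU_1})\subset\calU_2$, and a \emph{squeezing}
if moreover $\psi\in\Cont_0(V)$. Let $B(R)=\{\pi|z|^2<R\}\subset\R^{2n}$.

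\begin{thm}[Eliashberg--Kim--Polterovich \cite{ekp}, Chiu \cite{chiu},
Fraser \cite{fraser}]\label{thm:known}
For $R\ge1$ there is no coarse squeezing of $\wh B(R)$ into itself. For $R<1$ and
$n\ge2$ there is a squeezing of $\wh B(R)$ into itself.
\end{thm}

The squeezing and the case $R\in\N$ are in \cite{ekp}. For general $R\ge1$, Chiu,
following an idea of Tamarkin, excluded squeezings, and Fraser excluded coarse
squeezings. There are now other proofs for integers \cite{sandon,am,cu} and a
proof of Chiu's theorem by generating functions \cite{fsz}. Zhang \cite{zhang}
extended Chiu's obstruction to large convex toric domains. For other Liouville
manifolds there are non-equivariant criteria, \cite[Proposition 1.26]{ekp} and
\cite[Theorem 1.22]{am}, which generalize the integer case and apply when a
Floer-theoretic invariant of the domains can be evaluated; see the survey
\cite{survey}. Fraser \cite[Section 4]{fraser} conjectured that coarse
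non-squeezing at large scale holds in all sufficiently stabilized Liouville
manifolds.

We prove non-squeezing with no hypothesis on the manifold or on the shape of the
domain. For an open set $U\subset M$ let $\cp(U)$ be the supremum of $\max h$ over
all $h\in C_c^\infty(U)$ whose Hamiltonian flow has no non-constant orbit of
period at most $1$ that is contractible in $M$. Then $\cp(\mu U)=\mu\,\cp(U)$.
Also $\cp(U)$ is at least the Hofer--Zehnder capacity \cite{hz}, so $\cp(U)\ge R$
if $B(R)$ embeds symplectically in $U$. Bounded means relatively compact.

\begin{thm}\label{thm:main}
Let $M$ be a Liouville manifold and $U\subset M$ a bounded open set with
$\cp(U)\ge1$.
\begin{itemize}
\item[(a)] There is no squeezing of $\wh U$ into itself.
\item[(b)] There is no coarse squeezing of $\wh U$ into itself if $\partial U$
misses the core, or if $\partial U$ is displaceable by a compactly supported
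Hamiltonian isotopy.
\end{itemize}
\end{thm}

In a stabilized manifold $M_0\times\R^{2l}$, $l\ge1$, every compact set is
displaceable. In any $M$ the boundary of a star-shaped domain misses the core.
So Fraser's conjecture holds in the following stronger form.

\begin{cor}\label{cor:conj}
Let $U\subset M$ be non-empty, bounded and open. Assume that $M$ is stabilized or
that $U$ is star-shaped. Then for every $\mu>0$ with $\mu\,\cp(U)\ge1$ there is no
coarse squeezing of $\wh{\mu U}$ into itself.
\end{cor}

Let $Z(R)=\{\pi|z_1|^2<R\}$. By \cite[Theorem 1.6]{ekp}, for $n\ge2$ every bounded
open set with closure in $\wh Z(1)$ can be squeezed into $\wh B(r)$ for all $r>0$.
This gives the exact threshold for ellipsoids, polydiscs and many sets with no
symmetry or convexity.

\begin{cor}
Let $n\ge2$ and let $U$ be bounded and open with $B(R)\subset U\subset Z(R)$. Then
$\wh U$ can be squeezed into itself if and only if $R<1$. The same holds for
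coarse squeezing.
\end{cor}

Fraser observed that her theorem is equivalent to a lower bound for the room
needed to squeeze a small ball, and she left open the gap between this bound and
the constructions of \cite{ekp}. In Section~\ref{sec:room} we show that her bound
is exact.

\begin{thm}\label{thm:room}
Let $n\ge2$ and $0<R<R'$. There is a squeezing of $\wh B(R)$ into itself by an
isotopy supported in $\wh B(R')$ if and only if $R<1/b<R'$ for some $b\in\N$. In
that case such isotopies squeeze $\wh B(R)$ into $\wh B(r)$ for every $r>0$.
\end{thm}

\begin{rem}[Sharpness]
Every $M$ contains a symplectic copy of $B(2)$, over which $V$ is standard. So by
Theorem~\ref{thm:room} the constant $1$ in Theorem~\ref{thm:main} cannot be lowered
in any $M$ with $n\ge2$. The product form of the domain is also essential. By
\cite{hh}, $\partial\wh B(R)$ is $C^0$-close to a convex hypersurface, and the
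domain bounded by the latter squeezes into itself \cite[Remark 1.1]{ekp}.
\end{rem}

As in \cite{chiu,fraser} we use a $\Z_p$-symmetry with $p$ a large prime. As in
\cite{chiu,zhang} the obstruction is divisibility by the equivariant parameter
$u$. Those works compute the invariants of their domains, which we cannot do.
We use instead that a squeezing of $\wh U$ into itself displaces
$\partial U\times S^1$. This forces every class that comes from both the inside
and the outside of $\wh U$ to be infinitely divisible by $u$, hence zero. The
capacity hypothesis provides a non-zero class of this kind.

\tableofcontents

\section{Squeezing vs.\ displacement in finite covers}\label{sec:covers}

For a smooth function $f:M\to\R$, proper and bounded below, put
\[
U_j^-=\{f<-j\},\qquad \Sigma_j=\{|f|\le j\},\qquad U_j^+=\{f>j\}.
\]
We deduce Theorem~\ref{thm:main} from the following statement.

\begin{thm}\label{thm:cover}
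No such $f$ and no $\psi\in\Cont(V)$ satisfy all three conditions:
\begin{itemize}
\item[(i)] $\psi(\{f\le5\}\times S^1)\subset\wh{U_5^-}$;
\item[(ii)] $\cp(U_5^-)>1$;
\item[(iii)] for some $N\in\N$, an element of $\Cont_0(V)$ displaces
$\wh{\Sigma_5/N}$ from itself.
\end{itemize}
\end{thm}

For $l\in\N$ the map $\pi_l(m,t)=(lm,lt)$ is an $l$-fold covering of $V$ by itself.
It satisfies $\pi_l^*\alpha=l\alpha$ and $\pi_l^{-1}(\wh D)=\wh{D/l}$. Its deck
group is generated by $t\mapsto t+1/l$. A contact isotopy with Hamiltonian $k$
lifts to one with Hamiltonian $k\circ\pi_l/l$. Let $\mathbf e$ be the free homotopy
class of $\mathrm{pt}\times S^1$.

\begin{lem}\label{lem:lift}
Some positive power of any $\psi\in\Cont(V)$ lifts under $\pi_l$ to a
contactomorphism that commutes with the deck group and preserves the
coorientation and the class $\mathbf e$.
\end{lem}

\begin{proof}
Principal $\Z_l$-bundles are classified by the finite group $H^1(V;\Z_l)$. A power
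of $\psi$ fixes the class of $\pi_l$, and so lifts equivariantly. Outside a compact
set the lift is locally a deck transformation, which gives the other claims.
\end{proof}

The next lemma deals with coarse squeezings. Its proof is modelled on the
Alexander trick and the ``belt buckle'' trick of geometric topology.

\begin{lem}\label{lem:buckle}
Let $\Sigma\subset M$ be compact and disjoint from the core. If some
$\psi\in\Cont(V)$ displaces $\wh\Sigma$, then for some $N$ an element of
$\Cont_0(V)$ displaces $\wh{\Sigma/N}$.
\end{lem}

\begin{proof}
Rescale $W$ so that it misses $\Sigma$. The map $t\circ\psi-t:V\to S^1$ has compact
support and defines a class in $H^1_c(V;\Z)\cong H^1_c(M;\Z)$. Represent this class
by $\varphi:M\to S^1$ supported in $W$. The forms $\alpha+s\,d\varphi$ are contact.
By Gray's theorem the shear $(m,t)\mapsto(m,t+\varphi(m))$ is therefore smoothly
isotopic, with support in $\wh W$, to a contactomorphism $\chi$. Replace $\psi$ by
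$\psi\chi^{-1}$, which does not change it on $\wh\Sigma$. Now $t\circ\psi-t$ has a
compactly supported real lift. Hence $\psi$ lifts to a contactomorphism
$\tilde\psi$ of $M\times\R$ that commutes with integer translations and is
supported in $lW\times\R$ for some $l\in\N$.

Let $\Delta_\mu(m,t)=(\mu m,\mu t)$ and
$\psi_\mu=\Delta_\mu\tilde\psi\Delta_\mu^{-1}$. The map $\psi_{1/l}$ commutes with
integer translations and is supported in $W\times\R$. So
$\phi=\tilde\psi\,\psi_{1/l}^{-1}$ commutes with them and displaces
$\Sigma\times\R$. It is the end of the contact isotopy $\psi_\mu\psi_{1/l}^{-1}$,
$1/l\le\mu\le1$, supported in $lW\times\R$. Cutting off the Hamiltonian of this
isotopy gives $g\in\Cont_0(M\times\R)$ with $g=\phi$ on $M\times[-1,1]$.

For large $N$ we may regard $g$ as an element of $\Cont_0(M\times\R/N\Z)$. On this
manifold $g^{-1}\phi$ has compact support in $M\times(0,N)$. Conjugating it by
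$\Delta_\mu$, with $\mu$ decreasing from $1$, deforms it to some $\chi'$ supported
in $W\times(0,N)$. Then $\phi\chi'^{-1}$ lies in $\Cont_0(M\times\R/N\Z)$ and
displaces $\Sigma\times\R/N\Z$. Conjugate it by $\Delta_{1/N}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, given Theorem~\ref{thm:cover}]
Suppose $\psi(\overline U\times S^1)\subset\wh U$. By compactness the same holds
for $\mu U$ when $\mu$ is near $1$, and the hypotheses in (b) are scale invariant.
So we may assume $\cp(U)>1$. Choose a compact $C\subset U$ with
$\psi(\overline U\times S^1)\subset\wh C$ and $\cp(\operatorname{int}C)>1$. Choose
$f$ with $f<-5$ on $C$ and $f>5$ outside $U$. Then (i) and (ii) hold, and $\psi$
displaces $\wh{\Sigma_5}$. In case (a) this is (iii) with $N=1$.

In case (b) take $C$ so large that $\Sigma_5\subset U\setminus C$ misses the core
or is displaceable. Then (iii) follows from Lemma~\ref{lem:buckle}, or by lifting
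the Hamiltonian isotopy to $V$.
\end{proof}

\begin{rem}
It is asked in \cite{fraser,fsz,survey} whether coarse squeezing and squeezing
differ in $\R^{2n}\times S^1$. For bounded $\calU$ they do not, by the classical
commutator trick. If $g\in\Cont_0$ displaces $\supp\psi\cup\overline\calU$, then
$\psi g\psi^{-1}g^{-1}$ lies in $\Cont_0$ and equals $\psi$ on $\overline\calU$.
\end{rem}

\section{$\Z_p$-equivariant Floer homology $G^{\Z_p}(-)$}\label{sec:floer}

Fix an odd prime $p$. All coefficients are in $\F_p$, and $\calR=\F_p[[u]]$. No
grading is used. We take two constructions from the literature. The first is
filtered Floer theory for compactly supported Hamiltonians in a non-trivial free
homotopy class, as in Biran--Polterovich--Salamon \cite{bps}. The second is its
$\Z_p$-equivariant version, due to Seidel \cite{seidel} and Shelukhin--Zhao
\cite{shz}; see also \cite{sugimoto} for non-contractible orbits. We recall the
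properties we use. Compactness is addressed under ``Technical arguments''.

\smallskip
{\bf Hamiltonians.}
Identify the symplectization of $V$ with
\[
X=M\times S^1\times(0,\infty),\qquad \Lambda=\lambda+\sigma\,dt,
\]
where $(m,t,\sigma)$ lies over $(m/\sigma,t)\in V$. Write $S\calU\subset X$ for the
preimage of $\calU\subset V$. A contactomorphism preserving the coorientation
lifts to a diffeomorphism preserving $\Lambda$. We use $\iota_{X_H}d\Lambda=-dH$.
Thus $X_\sigma=\partial_t$, and a contact Hamiltonian $k$ lifts to
$\sigma k(m/\sigma,t)$.

A \emph{Hamiltonian} is a smooth function $H_\tau(x)$ on $S^1\times X$ that is
constant outside a compact set. In smooth families this compact set is fixed. An
\emph{orbit} of $H$ is a $1$-periodic orbit in the class $\mathbf e$, and its action
is
\[
\calA_H(x)=\int_0^1H_\tau(x(\tau))\,d\tau-\int x^*\Lambda .
\]
The actions of the orbits form the \emph{spectrum}, a compact nowhere dense set.
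We shall use the following standard fact.
\begin{itemize}
\item[($*$)] A smooth family $H^s$ of compactly supported Hamiltonians with the
same time-one map has constant spectrum.
\end{itemize}
Indeed, the action of the orbit through $x$ has derivative
$\int_0^1\partial_sH^s_\tau(\phi^\tau_{H^s}x)\,d\tau$. As a function of $x\in X$ this
generates the variation of the time-one map and has compact support, so it is zero.

Let $\nu$ be the shift $t\mapsto t+1/p$. Call $H$ \emph{equivariant} if
$H_{\tau+1/p}\circ\nu=H_\tau$. Then $\calA_H$ is invariant under the $\Z_p$-action
generated by
\[
(Tx)(\tau)=\nu\,x(\tau-1/p).
\]
This is the usual symmetry of a $p$-th iterate, since
$\phi_H^1=(\nu^{-1}\phi_H^{1/p})^p$. The actions of the $T$-fixed orbits form the
\emph{fixed spectrum}. Every (equivariant) Hamiltonian is a $C^\infty$-limit of an
increasing sequence of (equivariant) Hamiltonians with non-degenerate orbits.

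\smallskip
{\bf Chain complexes.}
We use the convention in which the Floer differential increases action. For
non-degenerate $H$ let $CF(H)$ be the subcomplex spanned by the orbits of
\emph{positive} action, and $HF(H)$ its homology.

For equivariant $H$ there is an $\calR$-linear differential on
\[
CF^{\Z_p}(H)=CF(H)\otimes(\calR\oplus\calR\theta).
\]
It counts pairs consisting of a gradient line $w(s)$ of an invariant Morse
function on $S^\infty$ and a Floer cylinder for $H$ and $J_{w(s)}$, where $J_w$ is an
equivariant family of almost complex structures. Its action-preserving part is
\begin{equation}\label{eq:tate}
x\mapsto(1-T)x\,\theta,\qquad x\theta\mapsto u(1+T+\dots+T^{p-1})x,
\end{equation}
and its other terms increase action. Modulo $u$, the space $CF(H)\theta$ is a
subcomplex, and both it and the quotient are the ordinary Floer complex up to
sign. Let $HF^{\Z_p}(H)$ be the homology of $CF^{\Z_p}(H)$, let $HF'(H)$ be the
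homology modulo $u$, and put $HF^{\Tate}=u^{-1}HF^{\Z_p}$. We obtain exact
sequences
\begin{equation}\label{eq:exact}
HF^{\Z_p}\xrightarrow{\,u\,}HF^{\Z_p}\xrightarrow{\,q\,}HF',
\qquad
HF\xrightarrow{\,i\,}HF'\xrightarrow{\,r\,}HF .
\end{equation}

\smallskip
{\bf Monotonicity morphisms.}
Let $\calF$ be any of these four theories. For $H\le K$, monotone homotopies
(equivariant where appropriate) give functorial maps $\calF(H)\to\calF(K)$
compatible with \eqref{eq:exact}. If $K-H$ is constant, the map is induced by
inclusion of subcomplexes. For arbitrary $H$ define $\calF(H)$ as the direct limit
of $\calF(H')$ over non-degenerate $H'<H$. In particular
$\calF(H)=\varinjlim_{\delta\downarrow0}\calF(H-\delta)$.

The following deformation principle is familiar from \cite{bps}. In the Tate
theory it involves only the fixed orbits.

\begin{lem}\label{lem:transport}
Let $H^s$, $s\in[0,1]$, be a smooth family whose spectra avoid $0$. If
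$\calF=HF^{\Tate}$, assume this only for the fixed spectra. Then there is a
\emph{transport} isomorphism $\calF(H^0)\to\calF(H^1)$. Transport commutes with the
morphisms between two such families $H^s\le K^s$, with those from a common lower
bound, and with those to a common upper bound.
\end{lem}

\begin{proof}
By compactness the relevant spectra avoid some $[-2\delta,2\delta]$. For
$-2\delta\le a\le b\le2\delta$ the map $\calF(H^s+a)\to\calF(H^s+b)$ is then an
isomorphism. Indeed, for close non-degenerate approximations the quotient complex
is zero or, in the Tate case, spanned by free $\Z_p$-orbits. In the latter case
\eqref{eq:tate} is acyclic once $u$ is inverted, and the action filtration is
finite.

If $|H^s-H^{s'}|<\delta$, consider
$H^{s'}-2\delta\le H^s-\delta\le H^{s'}\le H^s+\delta$. Both composites of two
consecutive morphisms are isomorphisms, so all three morphisms are. Compose the
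isomorphisms $\calF(H^s)\leftarrow\calF(H^s-\delta)\to\calF(H^{s'})$ along a fine
subdivision. They can also be written as
$\calF(H^s)\to\calF(H^s+\delta)\leftarrow\calF(H^{s'})$, and the compatibilities
follow from functoriality.
\end{proof}

{\bf Invariants of domains.}
Let $\calU\subset V$ be open. Call $H$ \emph{admissible for $\calU$} if $H\le-1$
outside a compact subset of $S\calU$. Put $G(\calU)=\varinjlim HF(H)$, the limit
over admissible $H$. For $\nu$-invariant $\calU$ define $G^{\Z_p}(\calU)$ and
$G'(\calU)$ in the same way. These are covariant under inclusions and satisfy
\eqref{eq:exact}. We write $\iota$ for the maps induced by $\calU\subset V$, and set
\[
I(\calU)=\iota\big(G^{\Z_p}(\calU)\big)\subset G^{\Z_p}(V).
\]
A contactomorphism $\psi$ that commutes with $\nu$ and preserves the coorientation
and $\mathbf e$ carries all Floer data to Floer data. So it induces an
$\calR$-linear automorphism $\psi_*$ of $G^{\Z_p}(V)$ with
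\begin{equation}\label{eq:inv}
\psi_*I(\calU)=I(\psi\,\calU).
\end{equation}

\begin{lem}\label{lem:sum}
If $\calU_1\cap\calU_2=\emptyset$, then
$G(\calU_1)\oplus G(\calU_2)\to G(\calU_1\cup\calU_2)$ is an isomorphism.
\end{lem}

\begin{proof}
Take autonomous $H_j\ge0$ with compact support in $S\calU_j$. Their orbits fill a
compact subset of $\{H_j>0\}$, and we perturb there to make them non-degenerate.
The resulting Hamiltonians $H_j-1$ and $H_1+H_2-1$ are cofinal. The orbits of
$H_1+H_2$ are those of $H_1$ and those of $H_2$, with the same actions. For the
linear homotopy from $H_j$ to $H_1+H_2$, the constant cylinder over an orbit of
$H_j$ is a regular solution, and every other solution increases action. Hence
$CF(H_1-1)\oplus CF(H_2-1)\to CF(H_1+H_2-1)$ is triangular with invertible
diagonal.
\end{proof}

{\bf Technical arguments.}
A \emph{box} is a compact domain $\calB\subset X$, together with a primitive $\eta$
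of $d\Lambda$ on all of $X$ whose Liouville field points outwards along
$\partial\calB$. Rounding the corners of $cW\times S^1\times[1/c,c]$ and taking
$\eta=\Lambda-dt$ gives \emph{standard} boxes, which are $t$-invariant and exhaust
$X$.

Floer data consist of a box whose interior contains the support of $dH$, and
compatible almost complex structures of contact type near $\partial\calB$. In the
equivariant case the box is $\nu$-invariant. The part of a cylinder outside $\calB$
is holomorphic, and the integrated maximum principle \cite[Lemma 7.2]{as} shows
that it is empty. There is no bubbling since $X$ is exact. So the moduli spaces
have the usual compactifications.

The almost complex structure outside $\calB$ plays no role. Any finite collection
of data can therefore be modified, without changing its moduli spaces, to share
one large standard box. The usual homotopies then give independence of choices.
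The lift of a contactomorphism takes boxes to boxes, which justifies
\eqref{eq:inv} without an isotopy.

\subsection{Results for $\wh U$: proof of non-squeezing}\label{sec:results}

Theorem~\ref{thm:cover} follows from two propositions, which are proved in
Section~\ref{sec:comp}.

\begin{prop}\label{prop:class}
{\rm(a)} The $\calR$-module $G^{\Z_p}(V)$ is free of finite rank, and the map
$i:G(V)\to G'(V)$ is injective.

{\rm(b)} Let $D^\pm\subset M$ be open with $\cp(D^\pm)>1$. Then
$I(\wh{D^-/p})\cap I(\wh{D^+/p})\ne0$ for all large primes $p$.
\end{prop}

With $f$ as in Section~\ref{sec:covers}, put $\calU_j^\pm=\wh{U_j^\pm/p}$ and
$E_j=G(\calU_j^-)\oplus G(\calU_j^+)$. Define $E_j'$ and $E_j^{\Z_p}$ similarly.
Inclusions give maps $E_3\to E_2\to E_1\to G(V)$.

\begin{prop}\label{prop:wall}
Assume condition {\rm(iii)} of Theorem~\ref{thm:cover}. For all large primes $p$
and $j=2,3$, the kernel of $E_j\to G(V)$ maps to zero in $E_{j-1}$.
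\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Suppose (i)--(iii) hold. The set $U_3^+$ contains all large dilates of a ball whose
closure misses the core, so $\cp(U_3^+)=\infty$. Put
$L_j=I(\calU_j^-)\cap I(\calU_j^+)$. Fix $p$ so large that
Proposition~\ref{prop:wall} applies and, by Proposition~\ref{prop:class},
$L_3\ne0$.

\emph{We first show $L_3=L_1$.} Condition (i) passes to positive powers of $\psi$.
So Lemma~\ref{lem:lift} gives an equivariant $\tilde\psi$ with
$\tilde\psi(\calU_1^-)\subset\calU_3^-$ and
$\tilde\psi^{-1}(\calU_1^+)\subset\calU_3^+$. By \eqref{eq:inv},
\[
\tilde\psi_*I(\calU_1^-)\subset I(\calU_3^-)\subset I(\calU_1^-).
\]
The ascending chain $\tilde\psi_*^{-k}I(\calU_1^-)$, $k\ge0$, stabilizes because
$G^{\Z_p}(V)$ is Noetherian. Hence both inclusions are equalities. The same
argument with $\tilde\psi^{-1}$ gives $I(\calU_3^+)=I(\calU_1^+)$.

\emph{We next show $L_3\subset uL_1$.} Let $w\in L_3$. Choose
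$x=(x^-,-x^+)\in E_3^{\Z_p}$ with $\iota x^\pm=w$, so that $x$ maps to zero in
$G^{\Z_p}(V)$. By Proposition~\ref{prop:wall}, $rq(x)$ vanishes in $E_2$. So
$q(x)=i(y)$ in $E_2'$ for some $y\in E_2$. Since $i$ is injective on $G(V)$, the
class $y$ maps to zero in $G(V)$. By Proposition~\ref{prop:wall} again it vanishes
in $E_1$. Thus $q(x)=0$ in $E_1'$, which means that $x^\pm=uz^\pm$ in
$G^{\Z_p}(\calU_1^\pm)$. Now $u\,\iota z^-=w=u\,\iota z^+$ and $G^{\Z_p}(V)$ is
torsion free. Hence $\iota z^-=\iota z^+\in L_1$ and $w\in uL_1$.

It follows that $L_3\subset uL_3$, so $L_3\subset\bigcap_ku^kG^{\Z_p}(V)=0$. This is
a contradiction.
\end{proof}

\subsection{Computations}\label{sec:comp}

{\bf Slow Hamiltonians.}
Let $H=H(m,\sigma)$ be a Hamiltonian that is negative at infinity and such that $0$
is a regular value of $H-\sigma$. Put
\[
O_H=\{H>\sigma\}\subset X,\qquad H^{[\mu]}(m,\sigma)=H(m/\mu,\sigma).
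\]
Call $H$ \emph{slow} if no function $H(\cdot,\sigma)$ on $M$ has a non-constant
contractible orbit of period at most $1$. The flow of $H^{[\mu]}(\cdot,\sigma)$ is
conjugate to that of $H(\cdot,\sigma)/\mu$. So $H^{[\mu]}$ is slow for large $\mu$,
and for all $\mu\ge1$ if $H$ is slow.

\begin{lem}\label{lem:slow}
For any finite set of slow Hamiltonians $H$ there are isomorphisms
\[
HF(H)\cong H_c^*(O_H),\qquad
HF^{\Z_p}(H)\cong H_c^*(O_H)\otimes(\calR\oplus\calR\theta)
\]
under which the monotonicity morphisms are induced by extension by zero.
\end{lem}

\begin{proof}
We reduce to the Morse regime of Salamon--Zehnder \cite{sz}. The orbits of a slow
$H$ are the circles $\tau\mapsto(m,t+\tau,\sigma)$ through critical points of
$F=H-\sigma$, and their actions are the values of $F$. By
Lemma~\ref{lem:transport} we may subtract small constants to make all inequalities
between the given Hamiltonians strict, and then replace each $H$ by $H^{[\mu]}$
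with $\mu$ large.

Replacing $t(\tau)$ by $t(\tau)-\tau$ turns loops in the class $\mathbf e$ into
contractible loops, $T$ into rotation of loops, and $H^{[\mu]}$ into
$H^{[\mu]}-\sigma$. The conformally symplectic map
$(m,t,\sigma)\mapsto(m/\mu,t/\mu,\sigma)$ then turns the Floer equation into that of
$F/\mu$, with $t\in\R/\mu^{-1}\Z$. In these coordinates fix a standard box and a
$t$-invariant $J$, both independent of $\mu$. Perturb the functions $F/\mu$, the
linear homotopies between them, and $J$, so that the Morse data are regular. The
perturbations are made inside the box, do not depend on $\tau$, and are
$C^\infty$-small compared with $1/\mu$.

We claim that for large $\mu$ all Floer and continuation cylinders $v$ are
independent of $\tau$. They lift to the cover with $t\in\R$, whose geometry is
bounded uniformly in $\mu$. Their energy is $O(1/\mu)$, so $\sup|dv|\to0$. The field
$\xi=\partial_\tau v$ solves the linearized equation, so
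$|\nabla_s\xi+J\nabla_\tau\xi|=o(1)|\xi|$. Integration by parts gives
$\|\nabla_\tau\xi\|_{L^2}=o(1)\|\xi\|_{L^2}$. On the other hand $\xi$ has mean zero
in a chart containing the short loop $v(s,\cdot)$, so
$\|\xi\|_{L^2}\le C\|\nabla_\tau\xi\|_{L^2}$. Hence $\xi=0$. The same estimate shows
that the linearized operator is invertible on the non-zero Fourier modes. So the
data are regular for the Floer equation too.

Thus $CF(H)$ is the Morse cochain complex spanned by the critical points with
$F>0$, which computes $H^*_c(O_H)$, and the morphisms are those of Morse theory.
The data are invariant under rotation, so we may take $J_w$ independent of $w$. The
equivariant moduli spaces are then products. In a rigid pair either $w$ is
constant, or the pair contributes to the differential and its cylinder is
constant. The second kind gives \eqref{eq:tate}, which vanishes since $T=1$.
\end{proof}

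\begin{proof}[Proof of Proposition~\ref{prop:class}]
(a) Take $K=K(m,\sigma)\ge-1$, equal to $-1$ at infinity, as large as we wish on a
given standard box, and such that $K-\sigma$ is a defining function for a larger
standard box. Replace $K$ by a slow $K^{[\mu]}$. Such Hamiltonians are cofinal for
$V$, and $H_c^*(O_K)\to H_c^*(X)$ is an isomorphism for each of them. By
Lemma~\ref{lem:slow} the morphisms between them are isomorphisms. So
$G^{\Z_p}(V)=HF^{\Z_p}(K)$ is free of rank $2\dim G(V)<\infty$. Then
$\dim G'(V)=2\dim G(V)$, and $i$ is injective by \eqref{eq:exact}.

(b) Let $D$ be $D^-$ or $D^+$. Choose $h\in C_c^\infty(D)$ as in the definition of
$\cp$, with $\max h>1$. Its non-constant orbits of period at most $1$ have bounded
length. So they lie in finitely many free homotopy classes, all non-trivial. Take
$p$ so large that none of these classes has order $p$.

Choose $\beta\in C_c^\infty(0,\infty)$ with $0\le\beta(\sigma)\le\sigma$ such that
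$\varphi(m,\sigma)=\beta(\sigma)h(m)-\sigma$ exceeds $2$ somewhere. This is possible
because $\max h>1$. Let $a\in(1,2)$ be a regular value of $\varphi$, and put
\[
H(m,\sigma)=\beta(\sigma)\,h(pm/\sigma)-a .
\]
This Hamiltonian is admissible for $\wh{D/p}$. Along a trajectory of $H^{[\mu]}$,
$1\le\mu\le p$, the coordinate $\sigma$ is constant and the point $pm/(\mu\sigma)$
follows the flow of $h$ at speed $p\beta/(\mu\sigma)\le p/\mu$. In particular
$H^{[p]}$ is slow.

Consider a $T$-fixed orbit of $H^{[\mu]}$. Its $M$-component is $1/p$-periodic, and
so gives an orbit of $h$ of period at most $1$ whose $p$-th iterate is
contractible. By the choice of $p$ that orbit is constant. Hence the fixed spectrum
of $H^{[\mu]}$ consists of critical values of $\varphi-a$, and avoids $0$.

Take $K$ as in (a) above all the $H^{[\mu]}$, for both choices of $D$. By
Lemma~\ref{lem:transport}, $HF^{\Tate}(H)$ and $HF^{\Tate}(H^{[p]})$ have the same
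image in $HF^{\Tate}(K)=u^{-1}G^{\Z_p}(V)$. Apply Lemma~\ref{lem:slow} to $K$ and the
two Hamiltonians $H^{[p]}$. The sets $O_{H^{[p]}}$ are non-empty, and $O_K$ is
connected and oriented. So both images contain the generator $o$ of the top degree
of $H_c^*(O_K)$. For large $d$ the non-zero class $u^do$ therefore lies in
$I(\wh{D^-/p})$ and in $I(\wh{D^+/p})$.
\end{proof}

{\bf Displacing the boundary.}
Displaceability is known to force uniform vanishing in filtered symplectic
homology; see \cite{gs}. The next proof adapts that idea. Here the cost of the
displacement is a small multiple of $\sigma$ instead of a constant, and we remove it
by rescaling $\sigma$.

Fix smooth functions $\rho_1,\rho_2\ge0$ on $S^1$ of integral $1$, and a smooth
$\zeta:S^1\to[0,1]$ with $\zeta=0$ on $\{0\}\cup\supp\rho_1$ and $\zeta=1$ on
$\supp\rho_2$. Let $C_0\ge1$ be a bound for $\rho_1$, $\rho_2$ and $|\zeta'|$.

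\begin{proof}[Proof of Proposition~\ref{prop:wall}]
Fix $\epsilon\in(0,1/8)$ such that
\begin{equation}\label{eq:eps}
c\,\Sigma_{j-1}\subset\Sigma_j\qquad\text{for }|c-1|\le2\epsilon,\ j=2,\dots,5 .
\end{equation}
Let $l=\lfloor p/N\rfloor$. For large $p$ we have
$\Sigma_4/p\subset\Sigma_5/(Nl)$ by \eqref{eq:eps}. Lift the isotopy of (iii) under
$\pi_l$. For large $p$ the lift displaces $\wh{\Sigma_4/p}$, and its contact
Hamiltonian is bounded in absolute value by $\epsilon/C_0$. Fix such a $p$.

Put $\tilde f(m,\sigma)=f(pm/\sigma)$ and $\calO_j=\calU_j^-\cup\calU_j^+$. Then
$S\calO_j=\{|\tilde f|>j\}$, and $E_j=G(\calO_j)$ by Lemma~\ref{lem:sum}. Call a
function on $X$ \emph{radial} if it is a non-negative, compactly supported smooth
function of $(\tilde f,\sigma)$. Radial functions Poisson commute with each other
and with $\sigma$. Since $(\tilde f,\sigma):X\to\R\times(0,\infty)$ is proper, the
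Hamiltonians $H-1$ with $H$ radial compute $G(V)$. Those with
$\supp H\subset S\calO_j$ compute $G(\calO_j)$.

Let $x\in G(\calO_j)$ vanish in $G(V)$. Using a partition of unity in $\tilde f$,
we find radial $H$ and $Y$, supported in $\{|\tilde f|>j\}$ and $\{|\tilde f|<4\}$
respectively, such that $x$ comes from a class in $HF(H-1)$ that vanishes in
$HF(H+Y-1)$. We make four further choices, in this order.
\begin{itemize}
\item Lift the displacing isotopy to $X$ and cut it off outside the trace of
$\supp Y$. This gives a compactly supported isotopy $\Phi_s$, $s\in[0,1]$, with
Hamiltonian $|K_s|\le\epsilon\sigma/C_0$, such that $Y\circ\Phi_1^{-1}$ is supported
in $\{|\tilde f|>4\}$.
\item Choose a radial $Q\ge C_0(H+Y\circ\Phi_1^{-1})$ supported in $S\calO_j$. For
$1\le\mu\le\mu_1:=1/(1-2\epsilon)$ put $Q^\mu(m,\sigma)=Q(m,\mu\sigma)$. By
\eqref{eq:eps} the $Q^\mu$ are supported in one compact subset of $S\calO_{j-1}$.
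\item Choose a compactly supported $\kappa=\kappa_1(\sigma)\kappa_2(m)\ge0$, with
$|\kappa_1'|\le2$ and $0\le\kappa_2\le1$, which equals $\sigma$ near the supports of
$H$, $Y$, all $K_s$ and all $Q^\mu$. It commutes with $H$, $Y$ and the $Q^\mu$, and
$C_0|K_s|\le\epsilon\kappa$.
\item Choose $a>1$ outside the spectra of $H$, $H+Y$, $H+Y+\epsilon\kappa$, $Q$ and
$Q+2\epsilon\kappa$. Take it so close to $1$ that $x$ comes from a class in
$HF(H-a)$ that vanishes in $HF(H+Y-a)$.
\end{itemize}

(I) \emph{Separating $H$ and $Y$ in time.} Let $\rho_k^s=1-s+s\rho_k(\tau)$. By
($*$) we can transport along the families
\[
\rho_1^sH-a\ \le\ \rho_1^sH+\rho_2^sY-a .
\]
The left family is bounded by $C_0H-1$, which is admissible for $\calO_j$. So $x$
comes from a class $y\in HF(\rho_1H-a)$ that vanishes in $HF(\rho_1H+\rho_2Y-a)$.

\smallskip
(II) \emph{Moving $Y$.} The paths
$\tau\mapsto\phi_\kappa^{\epsilon\tau}\,\Phi_{s\zeta(\tau)}\,
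\phi^\tau_{\rho_1H+\rho_2Y}$, $s\in[0,1]$, have the same end points. They are
generated by
\[
P^s=\epsilon\kappa+\big(s\zeta'K_{s\zeta}+\rho_1H+\rho_2\,Y\circ\Phi_s^{-1}\big)
\circ\phi_\kappa^{-\epsilon\tau}.
\]
Since the flow of $\kappa$ preserves $\kappa$, $H$ and $Q$, we have
\[
P^s\ge\rho_1H,\qquad P^0=\epsilon\kappa+\rho_1H+\rho_2Y,\qquad
P^1\le Q+2\epsilon\kappa .
\]
By ($*$) every $P^s$ has the spectrum of $H+Y+\epsilon\kappa$. The class $y$
vanishes in $HF(P^0-a)$, hence by transport in $HF(P^1-a)$. So its image
$z\in HF(Q-a)$ represents $x$ and vanishes in $HF(Q+2\epsilon\kappa-a)$.

\smallskip
(III) \emph{Removing $\kappa$.} For $c\in\{0,2\epsilon\}$ and $1\le\mu\le\mu_1$ put
$c_\mu=1-\mu(1-c)$, so that $|c_\mu|<1/2$. We claim that the spectrum of
$Q^\mu+c_\mu\kappa$ does not depend on $\mu$. Its flow preserves $\supp Q^\mu$.
Outside this set $|\dot t|\le2|c_\mu|<1$, so there are no orbits there. The orbits
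are therefore those of $Q^\mu+c_\mu\sigma$. Up to translation in $t$, such an orbit
is given by a number $\sigma'=\mu\sigma$ and a contractible $1$-periodic orbit
$\gamma$ of $Q(\cdot,\sigma')$ for which $t$ winds once. The winding condition and
the action are
\[
\int_0^1\partial_\sigma Q(\gamma,\sigma')\,d\tau=1-c,\qquad
\calA=\int_0^1Q(\gamma,\sigma')\,d\tau-\int\gamma^*\lambda-(1-c)\sigma' .
\]
Neither involves $\mu$, which proves the claim.

Now transport along the families
\[
Q^\mu+(1-\mu)\kappa-a\ \le\ Q^\mu+\big(1-\mu(1-2\epsilon)\big)\kappa-a .
\]
The left family has an upper bound admissible for $\calO_{j-1}$. So $z$ is carried
to a class with the same image in $G(\calO_{j-1})$. This class vanishes in the
homology of the right-hand Hamiltonian at $\mu=\mu_1$. That Hamiltonian is
$Q^{\mu_1}-a$, which is admissible for $\calO_{j-1}$. Hence $x$ vanishes in
$G(\calO_{j-1})$.
\end{proof}

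\section{The exact squeezing room}\label{sec:room}

We now prove Theorem~\ref{thm:room}. Let $M=\C^n$ and
$\lambda=\frac12(x\,dy-y\,dx)$. After reversing $t$ we may use the contact form
$dt-\lambda$. The function $E=\pi|z|^2$ generates the rotations $e_t=e^{2\pi it}$.
All Hamiltonians in this section are functions on $(\C^n\setminus0)\times S^1$ that
are homogeneous like $E$, extended by zero to $z=0$.

The tool is a version of \cite[Lemma 1.21]{ekp}. Let $\gamma_t^s$, with $t\in S^1$,
$s\in[0,1]$ and $\gamma^0_t=\mathrm{id}$, be a family of loops of homogeneous
symplectomorphisms of $\C^n\setminus0$. The loops need not be based. Let
$\Gamma^s_t$ be their Hamiltonians. Given $H$, put
\[
H^s_t=\Gamma^s_t+H_t\circ(\gamma_t^s)^{-1}.
\]

\begin{lem}\label{lem:move}
If $H^s>E/R'$ for all $s$, then a contact isotopy supported in $\wh B(R')$ takes
$\{H\le1\}$ to $\{H^1\le1\}$.
\end{lem}

\begin{proof}
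The map
$(z,t)\mapsto\big(\gamma^s_tz/\sqrt{1+\Gamma^s_t(\gamma^s_tz)},\,t\big)$ pulls
$dt-\lambda$ back to $(dt-\lambda)/(1+\Gamma^s_t(\gamma^s_tz))$. On $\{H=1\}$ this
denominator equals $H_t^s(\gamma_t^sz)>0$, and the map takes $\{H=1\}$ onto
$\{H^s=1\}\subset\wh B(R')$. Apply the contact isotopy extension theorem near this
compact hypersurface.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:room}]
Necessity is Fraser's observation \cite[Section 4]{fraser}. Suppose no $b$ exists.
Then either $R\ge1$, and Theorem~\ref{thm:known} applies, or
$1/(b+1)\le R<R'\le1/b$ for some $b\in\N$. The map
$(z,t)\mapsto(e_{bt}z/\sqrt{1+bE(z)},t)$ is a contactomorphism of $V$ onto
$\wh B(1/b)$. It takes $\wh B(R/(1-bR))$ to $\wh B(R)$, and $R/(1-bR)\ge1$. So
Theorem~\ref{thm:known} applies again.

Now let $1/R=b+\epsilon$ with $\epsilon>0$, and choose $0<\eta<b-1/R'$ and $C>1/r$.
Let $\rho_1,\rho_2,\zeta,C_0$ be as in Section~\ref{sec:comp}, now as functions of
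$t$. Since $n\ge2$, there are a path $w_s$ of unitary maps from the identity, with
Hamiltonian $|K_s|\le\eta E/C_0$, and a small closed ball $D\subset\C P^{n-1}$ such
that $w_1D\cap D=\emptyset$. Choose $a:\C P^{n-1}\to[0,C]$ that equals $C$ outside
$D$ and vanishes on a non-empty open set. Put $A=aE$ and $A'=A\circ w_1^{-1}$. Both
commute with $E$, and near every point one of them equals $CE$. Hence
\[
\{A,A'\}=0,\qquad A+A'\ge CE .
\]
Starting from $H=(b+\epsilon)E$ we apply Lemma~\ref{lem:move} three times. Between
applications we may decrease $H$, since this only enlarges $\{H\le1\}$.

\smallskip
(I) The support of $A$ in $S^{2n-1}$ misses a point, and the punctured sphere is the
standard contact $\R^{2n-1}$. Cut-off dilations therefore contract the contact form
on this support as strongly as we wish. Lifting them gives a path $g_s$ of
homogeneous symplectomorphisms from the identity with
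$\epsilon E\circ g_1^{-1}\ge C_0A$. Take $\gamma_t^s=e_{bt}\,g_s\,e_{-bt}$, which is a
loop because $b$ is an integer. Then
\[
H^s=bE+\epsilon E\circ g_s^{-1}\circ e_{-bt}>bE,\qquad
H^1\ge bE+(\rho_1+\rho_2)A .
\]

(II) For $H=bE+(\rho_1+\rho_2)A$ take $\gamma^s_t=w_{s\zeta(t)}$. Then
\[
H^s\ge(b-\eta)E+\rho_1A+\rho_2\,A\circ w_s^{-1}.
\]

(III) For $H=(b-\eta)E+\rho_1A+\rho_2A'$ take
$\gamma_t^s=\phi_A^{s\ell_1(t)}\phi_{A'}^{s\ell_2(t)}$, where
$\ell_k(t)=\int_0^t(1-\rho_k)$. Since $E$, $A$ and $A'$ commute,
\[
H^s=(b-\eta)E+\big((1-s)\rho_1+s\big)A+\big((1-s)\rho_2+s\big)A' .
\]
In all three steps $H^s\ge(b-\eta)E>E/R'$. At the end $H^1\ge CE$, so
$\{H^1\le1\}\subset\wh B(r)$.
\end{proof}

\paragraph{Future work}
Two questions remain open. First, we do not know whether
Theorem~\ref{thm:main}(b) holds when $\partial U$ meets the core and is not
displaceable. The proof uses those hypotheses only to obtain condition (iii) of
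Theorem~\ref{thm:cover}. Second, although the constant $1$ is optimal, we have not
found the exact threshold for each individual $U$. We do not know whether, for
$n\ge2$, every star-shaped $U\subset\R^{2n}$ with $\cp(U)<1$ admits a squeezing of
$\wh U$ into itself.

\end{document}
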